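\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\comp}{comp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Matrix--Tree Theorem modulo eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05B35, 05C50; Secondary 05B20, 68Q17, 68W20}
\keywords{binary matroid, critical group, delta-matroid, Matrix--Tree Theorem, modular counting, totally unimodular matrix}

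\begin{document}

\begin{abstract}
The critical group of a graph or map counts spanning trees or quasi-trees because the minors of an associated matrix are $0$ or $\pm1$. We determine how much of this survives without unimodularity. For every binary matroid we prove a Matrix--Tree Theorem modulo $8$, in which the Laplacian determinant is corrected by an explicit cubic polynomial in the transfer current matrix.

The correction term characterises total unimodularity by a single congruence. This gives a randomised polynomial-time test for total unimodularity that makes no use of Seymour's decomposition theorem. The test runs in polylogarithmic parallel time, and it leads to a randomised polynomial-time algorithm for finding a smallest violating submatrix.

The modulus is best possible. Unless $\mathrm{NP}=\mathrm{RP}$, the bases of a binary matroid can be counted modulo $k$ in polynomial time if and only if $k$ divides $8$, and the feasible sets of a binary delta-matroid if and only if $k$ divides $4$.
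\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Kirchhoff's Matrix--Tree Theorem counts the spanning trees of a graph by a determinant, which is also the order of the graph's critical group. The theorem extends to the bases of a regular matroid~\cite{Maurer}. Merino, Moffatt and Noble~\cite{MMN} defined a critical group for a graph embedded in an orientable surface and showed that its order is the number of spanning quasi-trees. They observed that their count applies to every regular delta-matroid, and Baker, Ding and Kim~\cite{BDK} developed the group in that generality.

Each of these results rests on the same fact. The determinant is a sum of squares of minors, and the matrix is \emph{totally} or \emph{principally unimodular}, so that every square is $0$ or $1$. Two questions arise. How can one tell whether a given matrix has this property? And what can be counted when it does not?

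For total unimodularity the first question has a celebrated answer. Seymour's decomposition of regular matroids~\cite{Seymour} gives a polynomial-time test, which Truemper~\cite{Truemper} refined to run in cubic time. As Walter and Truemper remark~\cite{WT}, the known polynomial-time tests all rest on that decomposition. They take the matrix apart recursively and recognise the pieces as graphic, cographic or sporadic. When the answer is negative they can produce a violating submatrix that is minimal under inclusion, but not necessarily one of least order.

The known answers to the second question are largely negative. Counting the bases of a binary matroid is $\#$P-complete, a result due to Vertigan for which a proof is given in~\cite{KN}. The Matrix--Quasi-tree Theorem extends to certain non-orientable maps~\cite{DK}, but counting quasi-trees in general is again $\#$P-complete~\cite{Whistler}.

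In this paper we address both questions with one identity. Since a square is congruent to $0$ or $1$ modulo $4$, the Laplacian determinant counts the bases of any binary matroid correctly modulo $4$. Modulo $8$ there is an error, which records exactly the minors congruent to $2$ modulo $4$. These are the minors that witness a failure of total unimodularity. We show that the error has a closed form. Hence one can detect, among exponentially many submatrices, a single one of determinant $\pm2$ by inverting one matrix and evaluating one double sum. The proof is elementary and uses no structure theory.

We also show that the identity marks the exact limit of tractability. For binary matroids, every modulus that does not divide $8$ is hard. For binary delta-matroids the modulus $8$ is itself hard, and the reduction passes through the directed medial graph that carries the chip-firing game of~\cite{MMN}. Our test for total unimodularity is randomised, and we do not obtain a test for principal unimodularity of general skew-symmetric matrices.

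\medskip

Section~\ref{sec:prelim} fixes notation and recalls the results that we use. Section~\ref{sec:summary} states the congruence and its consequences, and Section~\ref{sec:proof} proves it. We apply it to total unimodularity in Section~\ref{sec:tu} and to counting in Section~\ref{sec:count}. The hardness results are in Section~\ref{sec:hard}. We finish with examples and two open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bases and the Laplacian}

Let $C$ be an integer matrix with $r$ rows and with columns $c_e$ indexed by a finite set $E$. For $B\subseteq E$, let $C_B$ be the submatrix formed by the columns in $B$. A set $B$ of size $r$ is a \emph{basis} if $\det C_B$ is odd, and is \emph{defective} if $\det C_B\equiv2\pmod4$. We call $C$ \emph{full} if it has a basis. Its bases are then those of the binary matroid represented by $C$ modulo $2$, and every binary matroid arises in this way. The empty matrix has determinant $1$.

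Take an indeterminate $w_e$ for each $e\in E$. Put $W=\diag(w_e)$ and $w^B=\prod_{e\in B}w_e$, and define
\[
Q(C):=\sum_{B\text{ a basis}}w^B,\qquad H(C):=\sum_{B\text{ defective}}w^B .
\]
The \emph{Laplacian} of $C$ is $L:=CWC^t$, and we write $Z(C):=\det L$. The Cauchy--Binet formula gives $Z(C)=\sum_B(\det C_B)^2w^B$. An odd square is $1$ modulo $8$, so
\begin{equation}\label{eq:cb}
Z(C)\equiv Q(C)+4H(C)\pmod 8.
\end{equation}

Let $\cO$ be the ring of quotients of integer polynomials in the $w_e$ whose denominator is non-zero modulo $2$. Congruences between rational functions are taken in $\cO$. For polynomials this agrees with coefficientwise congruence. We have $\cO/2\cO=\F_2(w)$, and an element of $\cO$ is a unit exactly when it is non-zero modulo $2$. If $C$ is full then $Z(C)$ is a unit, so the \emph{transfer current matrix}
\[
K:=WC^tL^{-1}C
\]
has entries in $\cO$. For the reduced incidence matrix of a connected graph, this is the usual transfer current matrix of an electrical network with conductances $w_e$.

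\subsection{Unimodularity and critical groups}

A matrix is \emph{totally unimodular} if all its minors are $0$ or $\pm1$, and \emph{principally unimodular} if this holds for its principal minors. We need one classical fact; see~\cite{Camion} and~\cite[Theorem~19.3]{Schrijver}.

\begin{proposition}\label{prop:two}
A matrix with entries in $\{0,\pm1\}$ is totally unimodular if and only if it has no square submatrix of determinant $\pm2$.
\end{proposition}

For an $m\times n$ matrix $X$, the maximal minors of $C=(I_m\,|\,X)$ are, up to sign, the minors of $X$. A minor of order $j$ corresponds to a set $B$ containing $j$ columns of $X$.

If $A$ is a skew-symmetric integer matrix, then the cokernel of $I+A$ has order
\begin{equation}\label{eq:pf}
\det(I+A)=\sum_Y\bigl(\Pf A[Y]\bigr)^2 ,
\end{equation}
where $A[Y]$ runs over the principal submatrices. The critical group of a map is such a cokernel, with $A$ principally unimodular~\cite{MMN}. For a plane map one has
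\[
A=\begin{pmatrix}0&X\\-X^t&0\end{pmatrix},
\]
and the group is the cokernel of $I+XX^t$, which is the Laplacian of $(I\,|\,X)$ at $w=1$. A matrix $A$ of this block form is principally unimodular exactly when $X$ is totally unimodular.

For a symmetric matrix $A$ over $\F_2$, the sets $Y$ with $A[Y]$ non-singular are the \emph{feasible sets} of a binary delta-matroid. We call $A$ \emph{alternating} if its diagonal is zero.

\subsection{Counting problems}

For a fixed integer $k\geq2$ we consider two problems.
\begin{itemize}
\item \textsc{Bases mod $k$}: given a matrix over $\F_2$ with $r$ rows, compute modulo $k$ the number of its non-singular $r\times r$ submatrices.
\item \textsc{Feasible sets mod $k$}: given a symmetric matrix over $\F_2$, compute modulo $k$ the number of its feasible sets.
\end{itemize}
Let $s(F)$ be the number of satisfying assignments of a CNF formula $F$. A problem is \emph{$\#_p$P-hard} if computing $s(F)$ modulo the prime $p$ reduces to it by a polynomial-time Turing reduction. A polynomial-time algorithm for such a problem would imply $\mathrm{NP}=\mathrm{RP}$~\cite{VV}.

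We use two known reductions. The first is due to Valiant~\cite{Valiant}. The second is due to Barbanchon~\cite{Barbanchon}, together with the parsimonious reduction to planar satisfiability in~\cite{HMRS}.

\begin{theorem}\label{thm:known}
From a CNF formula $F$ one can construct in polynomial time
\begin{enumerate}
\item an integer matrix whose permanent is $s(F)$ times a known power of $4$;
\item a planar graph with exactly $6s(F)$ proper $3$-colourings.
\end{enumerate}
\end{theorem}

\section{The congruence, and a summary of results}\label{sec:summary}

\begin{definition}
For a square matrix $K$, let
\[
\Phi(K):=\sum_{e,f}K_{ef}\bigl(K_{ef}K_{fe}+(1-K_{ee})K_{ff}\bigr),
\]
where the sum is over all ordered pairs of indices, including those with $e=f$. If $C$ is full, then $\Phi(C)$ denotes the value of $\Phi$ at its transfer current matrix.
\end{definition}

\begin{theorem}[Matrix--Tree Theorem modulo $8$]\label{thm:main}
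Let $C$ be a full integer matrix with $r$ rows. Then
\begin{equation}\label{eq:main}
Z(C)\bigl(\Phi(C)-r\bigr)\equiv 2H(C)\pmod 4 .
\end{equation}
Consequently
\[
Q(C)\equiv Z(C)\bigl(1+2r-2\Phi(C)\bigr)\pmod 8 .
\]
\end{theorem}

The second congruence follows by doubling the first and using~\eqref{eq:cb}. The theorem has the following consequences.

\begin{itemize}
\item An $m\times n$ matrix $X$ with entries in $\{0,\pm1\}$ is totally unimodular if and only if $\Phi((I_m\,|\,X))\equiv m\pmod4$. (See Theorem~\ref{thm:char}.)
\item Total unimodularity has a randomised test of polynomial size and polylogarithmic depth, with one-sided error. (See Theorem~\ref{thm:test}.)
\item A smallest submatrix witnessing that a matrix is not totally unimodular can be found in randomised polynomial time. So can a smallest submatrix of an arbitrary integer matrix with determinant congruent to $2$ modulo $4$. (See Theorem~\ref{thm:smallest}.)
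\item The bases of any binary matroid can be counted modulo $8$ in deterministic polynomial time. (See Proposition~\ref{prop:eight}.)
\end{itemize}

The last of these is one part of a complete classification.

\begin{theorem}\label{thm:dichotomy}
Let $k\geq2$.
\begin{enumerate}
\item \textsc{Bases mod $k$} is solvable in polynomial time if $k$ divides $8$. Otherwise it is $\#_p$P-hard for some prime $p$ dividing $k$.
\item \textsc{Feasible sets mod $k$} is solvable in polynomial time if $k$ divides $4$. Otherwise it is $\#_p$P-hard for some prime $p$ dividing $k$, even for alternating matrices.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:lit}
The closest precedents concern permanents. Valiant~\cite{Valiant} showed that the permanent can be computed in polynomial time modulo any fixed power of $2$, and is hard for the other moduli. Bj\"orklund and Husfeldt~\cite{BH} used permanents modulo $4$ to find two disjoint paths of least total length. Bj\"orklund, Husfeldt and Kaski~\cite{BHK} used them to find a shortest even directed cycle, whose existence had previously been decided through a structure theorem. From these papers we take the strategy of testing an identity at a random point of a ring of characteristic $4$. The identity~\eqref{eq:main} itself appears to be new.

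It was suggested by Bos\'ak's theorem~\cite{Bosak} that a cubic bipartite graph on more than two vertices has an even number of Hamilton cycles. That theorem causes most terms in the cube of a determinant to cancel modulo $4$. The proof below does not use it.
\end{remark}

\section{The congruence holds}\label{sec:proof}

The proof is by deletion and contraction. Its main step shows that, modulo $4$, the cubic polynomial $\Phi$ changes only linearly when a column is added.

Let $C$ be full, and write $\ip{y}{z}:=y^tL^{-1}z$. Thus $K_{ef}=w_e\ip{c_e}{c_f}$. Fix an integer vector $c$ with $r$ entries, and put
\[
\kappa_e:=K_{ee},\qquad s_e:=\ip{c_e}{c},\qquad \rho:=\ip{c}{c}.
\]
We shall meet the following five sums over $E$:
\begin{gather*}
\alpha:=\sum_e w_e^2s_e^3,\qquad
\beta:=\sum_e w_es_e^3,\qquad
\gamma:=\sum_e\kappa_es_e,\\
\delta:=\sum_e(1-\kappa_e)w_es_e,\qquad
\eta:=\sum_{e,f}w_e^2w_fs_e^2s_f^2\ip{c_e}{c_f}.
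\end{gather*}

\begin{lemma}\label{lem:modtwo}
Modulo $2$ we have $\alpha\equiv\gamma\equiv\rho$, $\ \beta\equiv\eta\equiv\rho^2$ and $\delta\equiv0$.
\end{lemma}

\begin{proof}
Work in the field $\F_2(w)$. For $y\in\F_2^r$, the equation $LL^{-1}y=y$ reads
\begin{equation}\label{eq:one}
\sum_e w_e\ip{c_e}{y}\,c_e=y .
\end{equation}
Square each coordinate. The coordinates of $y$ and of the $c_e$ lie in $\F_2$, so
\begin{equation}\label{eq:two}
\sum_e w_e^2\ip{c_e}{y}^2\,c_e=y .
\end{equation}
Take $y=c$ in~\eqref{eq:two}. Pairing with $c$ gives $\alpha=\rho$. Pairing with $c_f$ gives $\sum_ew_e^2s_e^2\ip{c_e}{c_f}=s_f$, and hence $\eta=\beta$.

The form $\ip{\cdot}{\cdot}$ is symmetric and the characteristic is $2$, so the functions $y\mapsto\ip{y}{y}$ and $y\mapsto\ip{y}{c}^2$ are additive on $\F_2^r$. Each is therefore the restriction of a linear form on $\F_2(w)^r$. Applying these two forms to~\eqref{eq:one} with $y=c$ gives $\gamma=\rho$ and $\beta=\rho^2$.

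Finally, Equation~\eqref{eq:one} with $y=c_e$, paired with $c_e$, gives $\ip{c_e}{c_e}=\sum_fw_f\ip{c_e}{c_f}^2$. Using~\eqref{eq:two} with $y=c_f$, we obtain
\[
\sum_ew_e\kappa_e\,c_e=\sum_fw_f\sum_ew_e^2\ip{c_e}{c_f}^2\,c_e=\sum_fw_f\,c_f .
\]
Pairing this with $c$ gives $\delta=0$.
\end{proof}

Now let $g$ be a new index and $x$ a new indeterminate. Define a matrix $K(x)$ indexed by $E\cup\{g\}$ by setting, for $e,f\in E$,
\begin{equation}\label{eq:Kx}
\begin{aligned}
K(x)_{ef}&:=w_e\bigl(\ip{c_e}{c_f}-xs_es_f\bigr),&\qquad K(x)_{eg}&:=(1-x\rho)w_es_e,\\
K(x)_{gf}&:=xs_f,& K(x)_{gg}&:=x\rho .
\end{aligned}
\end{equation}
Let $C^+$ be obtained from $C$ by appending the column $c_g=c$. Its Laplacian is $L+w_gcc^t$. Putting $\lambda:=w_g/(1+w_g\rho)$, we have
\begin{equation}\label{eq:update}
Z(C^+)=(1+w_g\rho)Z(C),\qquad (L+w_gcc^t)^{-1}=L^{-1}-\lambda L^{-1}cc^tL^{-1}.
\end{equation}
Since $w_g(1-\lambda\rho)=\lambda$, the transfer current matrix of $C^+$ is $K(\lambda)$.

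\begin{lemma}\label{lem:affine}
Modulo $4$, the polynomial $\Phi(K(x))$ has degree at most one in $x$. Its constant term is $\Phi(C)$.
\end{lemma}

\begin{proof}
Write $\mu:=1-x\rho$. We divide the pairs $(e,f)$ in the definition of $\Phi$ into four classes.

Suppose first that $e,f\in E$. The second factor of the summand is
\[
w_ew_f\bigl(\ip{c_e}{c_f}-xs_es_f\bigr)^2+(1-\kappa_e+xw_es_e^2)(\kappa_f-xw_fs_f^2).
\]
Here the terms in $x^2$ cancel, and the coefficient of $x$ is
\[
-2w_ew_fs_es_f\ip{c_e}{c_f}+w_es_e^2\kappa_f-(1-\kappa_e)w_fs_f^2 .
\]
The first factor $K(x)_{ef}$ has $x$-coefficient $-w_es_es_f$. So these pairs together contribute a quadratic polynomial with constant term $\Phi(C)$ and with $x^2$-coefficient $2\eta-\alpha\gamma+\beta\delta$.

The pair $(g,f)$ with $f\in E$ contributes
\[
xs_f\bigl(x\mu w_fs_f^2+\mu(\kappa_f-xw_fs_f^2)\bigr)=x\mu\,\kappa_fs_f .
\]
The pair $(e,g)$ with $e\in E$ contributes
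\[
\mu w_es_e\bigl(x\mu w_es_e^2+(1-\kappa_e+xw_es_e^2)x\rho\bigr)
=x\mu\bigl(w_e^2s_e^3+\rho(1-\kappa_e)w_es_e\bigr),
\]
because $\mu+x\rho=1$. The pair $(g,g)$ contributes $x^2\rho^2$. Thus the pairs involving $g$ contribute in total
\begin{equation}\label{eq:border}
x(1-x\rho)(\gamma+\alpha+\rho\delta)+x^2\rho^2 .
\end{equation}

It follows that $\Phi(K(x))$ has degree at most two and constant term $\Phi(C)$. Its $x^2$-coefficient is
\[
2\eta-\alpha\gamma+\beta\delta-\rho(\gamma+\alpha+\rho\delta)+\rho^2
=2(\eta+\rho^2)-(\alpha+\rho)(\gamma+\rho)+\delta(\beta-\rho^2).
\]
By Lemma~\ref{lem:modtwo}, each of the three terms on the right is a product of two elements of $2\cO$. So the coefficient vanishes modulo $4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Modulo $4$, both sides of~\eqref{eq:main} depend only on the entries of the matrix modulo $4$. We therefore regard these entries as lying in $\ints/4\ints$, and compute in $\cO/4\cO$. Multiplying the matrix on the left by an invertible matrix over $\ints/4\ints$ changes none of $K$, $Z$ and $H$.

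We use induction on the number of columns. If there are exactly $r$ columns, then $K=I$, $\Phi=r$ and $H=0$, so~\eqref{eq:main} holds. Otherwise, choose a column $c=c_g$ outside some basis. The matrix then has the form $C^+$ with $C$ full, and we use the notation above.

\smallskip
\emph{Case 1: $c$ is non-zero modulo $2$.}
After row operations, $c$ is the last unit vector. Let $C'$ be obtained from $C$ by deleting its last row. Then $C'$ is full. The maximal minors of $C^+$ that use $g$ are, up to sign, the maximal minors of $C'$, so
\begin{equation}\label{eq:dc}
H(C^+)=H(C)+w_gH(C').
\end{equation}
The Laplacian $L'$ of $C'$ is the leading $(r-1)\times(r-1)$ block of $L$, and $\rho$ is the last diagonal entry of $L^{-1}$. Hence $Z(C')=\rho Z(C)$, and $\rho$ is a unit. Block inversion gives
\[
L^{-1}-\rho^{-1}L^{-1}cc^tL^{-1}=\begin{pmatrix}(L')^{-1}&0\\0&0\end{pmatrix}.
\]
So the block of $K(1/\rho)$ indexed by $E$ is the transfer current matrix of $C'$. At $x=1/\rho$ the expression~\eqref{eq:border} equals $1$, and therefore $\Phi(K(1/\rho))=\Phi(C')+1$.

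By Lemma~\ref{lem:affine}, the value of $\Phi(K(x))$ at $x=\lambda$ is determined by its values at $0$ and $1/\rho$:
\[
(1+w_g\rho)\,\Phi(C^+)=\Phi(C)+w_g\rho\bigl(\Phi(C')+1\bigr).
\]
Subtract $(1+w_g\rho)r$ and multiply by $Z(C)$. By~\eqref{eq:update} this gives
\[
Z(C^+)\bigl(\Phi(C^+)-r\bigr)=Z(C)\bigl(\Phi(C)-r\bigr)+w_gZ(C')\bigl(\Phi(C')-(r-1)\bigr).
\]
By induction and~\eqref{eq:dc}, the right-hand side is $2H(C^+)$.

\smallskip
\emph{Case 2: $c=2h$ for some vector $h$.}
Now every $s_e$ is a multiple of $2$. Thus $\rho$, $\alpha$ and all products $s_es_f$ vanish, and we have $\lambda=w_g$ and $Z(C^+)=Z(C)$. The block of $K(\lambda)$ indexed by $E$ is $K$. So~\eqref{eq:border} gives
\[
\Phi(C^+)=\Phi(C)+w_g\gamma=\Phi(C)+2w_g\sum_e\kappa_e\ip{c_e}{h}=\Phi(C)+2w_g\ip{h}{h},
\]
where the last step is Lemma~\ref{lem:modtwo} applied to $h$. By the Cauchy--Binet formula,
\[
Z(C)\ip{h}{h}=\sum_{J\subseteq E,\ |J|=r-1}\det(C_J\,|\,h)^2\,w^J .
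\]
Moreover, $\det(C_J\,|\,h)$ is odd exactly when $J\cup\{g\}$ is defective in $C^+$. Hence
\[
2w_gZ(C)\ip{h}{h}=2H(C^+)-2H(C),
\]
and~\eqref{eq:main} for $C^+$ follows from~\eqref{eq:main} for $C$.
\end{proof}

\section{Connections with total unimodularity}\label{sec:tu}

\begin{theorem}\label{thm:char}
Let $X$ be an $m\times n$ integer matrix and let $C=(I_m\,|\,X)$. Then $\Phi(C)\equiv m\pmod4$ if and only if no minor of $X$ is congruent to $2$ modulo $4$. If the entries of $X$ lie in $\{0,\pm1\}$, this holds if and only if $X$ is totally unimodular.
\end{theorem}

\begin{proof}
The matrix $C$ is full, so $Z(C)$ is a unit. By Theorem~\ref{thm:main} the congruence holds exactly when $H(C)$ vanishes modulo $2$. Distinct defective sets give distinct monomials of $H(C)$, so this happens exactly when there are no defective sets. The last assertion follows from Proposition~\ref{prop:two}.
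\end{proof}

For algorithms we clear denominators. Write $Z=Z(C)$, let $\widehat K:=ZK=WC^t\adj(L)\,C$, and put
\[
\Psi(C):=\sum_{e,f}\widehat K_{ef}\bigl(\widehat K_{ef}\widehat K_{fe}+(Z-\widehat K_{ee})\widehat K_{ff}\bigr)-rZ^3 .
\]
This is the polynomial $Z^3(\Phi(C)-r)$, so Theorem~\ref{thm:main} becomes
\begin{equation}\label{eq:psi}
\Psi(C)\equiv2\,Z(C)^2H(C)\pmod4 .
\end{equation}
Determinants and adjugates over any commutative ring have uniform division-free circuits of polynomial size and depth $O(\log^2r)$~\cite{Berkowitz}. Hence $\Psi(C)$ also has such circuits of polynomial size and polylogarithmic depth.

For $\ell=2\cdot3^j$, the polynomial $\xi^\ell+\xi^{\ell/2}+1$ is irreducible over $\F_2$. Let
\[
R_\ell:=(\ints/4\ints)[\xi]/(\xi^\ell+\xi^{\ell/2}+1).
\]
Then $R_\ell/2R_\ell$ is the field with $2^\ell$ elements, and $2y=0$ in $R_\ell$ if and only if $y\in2R_\ell$. By the Schwartz--Zippel Lemma~\cite{Schwartz}, an integer polynomial of degree $d$ that is non-zero modulo $2$ takes a unit value at a uniformly random point of $R_\ell^E$ with probability at least $1-d/2^\ell$.

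\begin{theorem}\label{thm:test}
There is a randomised parallel algorithm, using polynomially many processors and polylogarithmic time, that accepts every totally unimodular matrix and rejects every other integer matrix with probability at least $2/3$.
\end{theorem}

\begin{proof}
Let the input $X$ be $m\times n$. Reject if it has an entry outside $\{0,\pm1\}$. Otherwise let $C=(I_m\,|\,X)$, and take the least admissible $\ell$ with $2^\ell\geq9m$. Evaluate $\Psi(C)$ at a uniformly random point of $R_\ell^E$, and accept if and only if the value is zero. Ring elements have $O(\log m)$ bits, so the resource bounds follow from those for $\Psi(C)$.

If $X$ is totally unimodular, then $H(C)=0$ and the value is zero by~\eqref{eq:psi}. If not, then $Z(C)^2H(C)$ is non-zero modulo $2$ and has degree $3m$. With probability at least $2/3$ its value is a unit, and then the value of $\Psi(C)$ is non-zero.
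\end{proof}

In the language of~\cite{MMN}, this decides whether the order of the critical group $\ints^m/\langle I+XX^t\rangle$ equals the number of bases of the matroid represented by $(I\,|\,X)$ over the rationals.

The congruence gives the whole generating function of the defective sets, and not just their existence. We can therefore optimise over them.

\begin{theorem}\label{thm:smallest}
There is a randomised polynomial-time algorithm that, given an integer matrix $X$, with probability at least $2/3$ finds a square submatrix of least order among those with determinant congruent to $2$ modulo $4$, or correctly reports that there is none. The same holds for square submatrices with determinant outside $\{0,\pm1\}$.
\end{theorem}

\begin{proof}
Let $X$ be $m\times n$, let $C=(I_m\,|\,X)$, and let $j$ be the least order in question. Choose independent uniformly random elements $y_e\in R_\ell$. Substitute $w_e=y_e$ for the columns of $I_m$, and $w_e=ty_e$ for the columns of $X$, where $t$ is an indeterminate. Compute $\Psi(C)$ in $R_\ell[t]$. It has degree at most $3m$.

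If there is no defective set, the result is zero. Otherwise the coefficients of $H(C)$ below $t^j$ vanish identically. As polynomials in the $y_e$, the coefficient of $t^j$ in $H(C)$ and the constant term of $Z(C)$ have degree $m$ and are non-zero modulo $2$. With probability at least $1-2m/2^\ell$ both take unit values. In that event~\eqref{eq:psi} shows that the lowest non-zero term of $\Psi(C)$ has degree exactly $j$.

Having found $j$, consider the rows and columns of $X$ one at a time, and delete each one whose deletion leaves the least order equal to $j$. Every surviving row and column lies in every suitable submatrix of order $j$ of the final matrix. So the final matrix is itself such a submatrix. There are $m+n+1$ evaluations, so it suffices to take $2^\ell\geq6m(m+n+1)$.

For the last assertion, an entry outside $\{0,\pm1\}$ is a solution of order one. If there is no such entry, then Proposition~\ref{prop:two} shows that a smallest submatrix with determinant outside $\{0,\pm1\}$ has determinant $\pm2$. The two problems then have the same optimal solutions.
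\end{proof}

\section{Enumerating bases and feasible sets}\label{sec:count}

We now prove the positive halves of Theorem~\ref{thm:dichotomy}. We cannot simply put $w=1$ in Theorem~\ref{thm:main}, since $Z(C)$ may then be even, but one extra variable removes the difficulty.

\begin{proposition}\label{prop:eight}
\textsc{Bases mod $8$} is solvable in deterministic polynomial time.
\end{proposition}

\begin{proof}
Regard the input as an integer matrix $C$ with entries $0$ and $1$. If it is not full, the answer is $0$. Otherwise find a basis $B_0$. Put $w_e=1$ for $e\in B_0$ and $w_e=t$ for all other $e$. Then $Z(C)$ becomes a polynomial $Z(t)$ with odd constant term, and $H(C)$ becomes a polynomial $H(t)$.

Compute $Z(t)$ and $\Psi(C)$ in $(\ints/4\ints)[t]$. By~\eqref{eq:psi}, halving $\Psi(C)$ gives $Z(t)^2H(t)$ in $\F_2[t]$. Exact division then gives $H(t)$ modulo $2$. By~\eqref{eq:cb}, the number of bases is congruent to $\det(CC^t)-4H(1)$ modulo $8$.
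\end{proof}

\begin{proposition}\label{prop:four}
\textsc{Feasible sets mod $4$} is solvable in deterministic polynomial time.
\end{proposition}

\begin{proof}
If the input is alternating, lift it to a skew-symmetric integer matrix and reduce~\eqref{eq:pf} modulo $4$.

A general symmetric matrix $A$ reduces to this case by a standard bordering, used for example in~\cite{DK}. Let $v$ be the diagonal of $A$. Then $A'=A+vv^t$ is alternating, and so is
\[
A''=\begin{pmatrix}A'&v\\v^t&0\end{pmatrix}.
\]
For each set $Y$ we have $\det A[Y]=\det A'[Y]+v_Y^t\adj(A'[Y])\,v_Y$. If $|Y|$ is even, the second term vanishes, since the adjugate is alternating. If $|Y|$ is odd, the first term vanishes, and the second is the principal minor of $A''$ on $Y$ together with the last index. So $A$ and $A''$ have the same number of feasible sets.
\end{proof}

\section{The remaining moduli are hard}\label{sec:hard}

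All matrices and determinants in this section are over $\F_2$ unless stated otherwise. Both reductions are built from copies of the Fano matroid, which also appears in the proof of $\#$P-completeness in~\cite{KN}.

\subsection{Odd primes}

\begin{proposition}\label{prop:odd}
For every odd prime $p$, \textsc{Bases mod $p$} is $\#_p$P-hard.
\end{proposition}

\begin{proof}
Reduce the entries of the matrix in Theorem~\ref{thm:known}(1) modulo $p$ and read them as edge multiplicities. This shows that it suffices to count, modulo $p$, the perfect matchings of a bipartite multigraph $\Gamma$ with $2n$ vertices and $m\geq n$ edges.

Take a coordinate vector $u_i$ for each vertex $i$, and a further coordinate vector $z_e$ for each edge $e$. For an edge $e=ij$, let $\Pi_e$ be the span of $u_i$ and $u_j$. The columns belonging to $e$ are the four vectors of $z_e+\Pi_e$, together with $q:=(p-1)/2$ copies of each non-zero vector of $\Pi_e$.

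A basis contains, for each $e$, an independent set of columns belonging to $e$ that does not lie inside $\Pi_e$. Let $U_e$ be the intersection of its span with $\Pi_e$. A family of such independent sets forms a basis exactly when the span of the $u_i$ is the direct sum of the $U_e$. The number of independent sets giving a prescribed subspace $U_e$ is
\[
\begin{cases}
4&\text{if }\dim U_e=0,\\
2+4q=2p&\text{if }\dim U_e=1,\\
4+12q+12q^2=3p^2+1&\text{if }\dim U_e=2.
\end{cases}
\]
Modulo $p$, only families in which every $U_e$ is $0$ or $\Pi_e$ contribute, and these correspond to perfect matchings. So the number of bases is congruent to $4^{m-n}$ times the number of perfect matchings of $\Gamma$.
\end{proof}

\subsection{Powers of two}

Let $G$ be a connected simple plane graph, and let $uv$ be an edge lying on a cycle. The \emph{directed medial graph} of $G$ has a vertex for each edge of $G$. At each vertex of $G$, it has an arc from each incident edge to the next one in the rotation. Every vertex of the medial graph has two entering and two leaving arcs. Let $a'$ and $a$ be the arcs that enter and leave the medial vertex $uv$ around $u$, and let $b'$ and $b$ be those that do so around $v$. These four arcs are distinct.

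Delete the medial vertex $uv$, leaving $a,b,a',b'$ as dangling edges. Split every other medial vertex $f$ into two adjacent vertices $f_1$ and $f_2$, where $f_1$ receives the entering arcs and $f_2$ the leaving arcs. Call the result $\Gamma$. It is cubic and bipartite, with classes $V_1=\{f_1\}$ and $V_2=\{f_2\}$. The edges $a,b$ dangle from $V_1$ and the edges $a',b'$ dangle from $V_2$. Every component of $\Gamma$ contains a dangling edge, because the medial graph is connected.

Let $\tau$ be the number of proper edge-colourings of $\Gamma$ with colours $1,2,3$ in which $a,a'$ have colour $1$ and $b,b'$ have colour $2$. Let $P(G;3)$ be the number of proper $3$-colourings of $G$.

\begin{lemma}\label{lem:colour}
We have $\tau\equiv P(G;3)/6\pmod2$.
\end{lemma}

\begin{proof}
A colouring of the arcs extends to a proper edge-colouring of $\Gamma$ exactly when, at each medial vertex $f\neq uv$, the entering arcs have two different colours and the leaving arcs have the same two colours. The extension is then unique. There are two ways to pair the entering arcs at $f$ with the leaving arcs. Exactly one of them preserves colours when the condition holds at $f$, and otherwise either none or both do.

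So, modulo $2$, we may count choices of a pairing at every $f$, together with a colouring that is constant along the resulting trails. Each closed trail contributes a factor $3$. Hence $\tau$ is congruent to the number of choices of pairings for which the trail starting with $a$ ends with $a'$.

Choices of pairings correspond to sets $S\subseteq E(G)-\{uv\}$, in such a way that the trails follow the boundary walks of the plane graph $(V(G),S)$. The trail from $a$ ends with $a'$ exactly when the corners at $u$ and $v$ vacated by $uv$ lie on different boundary walks. These corners lie in a common face, and a face of a plane graph has one boundary walk for each component incident with it. The condition is therefore that $S$ \emph{separates} $u$ from $v$, meaning that they lie in different components of $(V(G),S)$.

Let $\comp(S)$ be the number of these components. In the subset expansion of the chromatic polynomial, pair $S$ with $S\cup\{uv\}$. This gives
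\[
P(G;3)=\sum_{S\text{ separates }u\text{ from }v}(-1)^{|S|}\bigl(3^{\comp(S)}-3^{\comp(S)-1}\bigr).
\]
Here $\comp(S)\geq2$, so every summand is an odd multiple of $6$.
\end{proof}

We next express $\tau$ in terms of minors. Let $C$ be the matrix whose $r$ rows are indexed by the edges of $\Gamma$, including the dangling ones. For each vertex of $\Gamma$ it has seven columns, namely the non-zero vectors supported on the three edges at that vertex. Put $D:=\{a,b,a',b'\}$. For $R\subseteq D$ and a set $J$ of $r-|R|$ columns, let $x_R(J)\in\{0,1\}$ be the determinant of the matrix formed by $C_J$ and the unit vectors of the rows in $R$. Define
\[
T:=\sum_{|J|=r-2}x_{R_1}(J)\,x_{R_2}(J)\,x_{R_3}(J),\qquad
R_1=\{a',b\},\quad R_2=\{a,b'\},\quad R_3=\{a,b\}.
\]

\begin{lemma}\label{lem:fano}
We have $T\equiv\tau\pmod2$.
\end{lemma}

\begin{proof}
By Laplace expansion, $x_{R_i}(J)$ is a sum over the ways of assigning each edge outside $R_i$ to one of its end vertices. The summand is a product of one minor for each vertex, formed from the rows assigned to that vertex and the columns of $J$ belonging to it.

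Expand all three determinants and sum over $J$. We obtain a sum over triples of assignments, of a product with one factor for each vertex. Suppose that a vertex receives the sets of edges $Y_1,Y_2,Y_3$ in the three assignments. Its factor is zero unless these sets have a common size $s$. In that case the factor is the number of $s$-subsets of its seven columns whose minors on $Y_1$, $Y_2$ and $Y_3$ are all non-zero. This number is as follows.
\begin{itemize}
\item For $s=0$ it is $1$, and for $s=3$ it is $28$.
\item For $s=1$ it is $4$, $2$ or $1$, according as there are one, two or three distinct sets among the $Y_i$.
\item For $s=2$, each non-zero vector of $\F_2^3$ is normal to exactly three independent pairs of columns, and the minor on $Y_i$ is the coordinate of the normal vector outside $Y_i$. So the number is odd exactly when the $Y_i$ are distinct.
\end{itemize}

Thus, in a term with odd product, each vertex has $s\in\{0,1,2\}$ and receives each of its edges in exactly $s$ of the three assignments. The values of $s$ at adjacent vertices add up to $3$. Each of $a,b$ lies in two of the sets $R_i$, and each of $a',b'$ lies in one. So $s=1$ at the ends of $a,b$ and $s=2$ at the ends of $a',b'$. Every component contains a dangling edge, so $s=1$ throughout $V_1$ and $s=2$ throughout $V_2$.

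Give an edge colour $i$ if, in the $i$-th assignment, it goes to its end in $V_1$ or fails to go to its end in $V_2$. This is a bijection between the terms with odd product and the colourings counted by $\tau$.
\end{proof}

By Theorem~\ref{thm:known}(2) and the last two lemmas, computing $T$ modulo $2$ is $\#_2$P-hard. The restrictions on $G$ are harmless: loops and parallel edges are easily dealt with, the chromatic polynomial is multiplicative over components, and trees are trivial. It remains to recover the parity of $T$ from our two counting problems.

\begin{proposition}\label{prop:sixteen}
\textsc{Bases mod $16$} is $\#_2$P-hard.
\end{proposition}

\begin{proof}
Identify $\F_2^D$ with the span of the unit vectors of the dangling rows, and let $\mathcal L$ be the set of its $35$ two-dimensional subspaces. Consider the sets $J$ of $r-2$ columns which, together with $\F_2^D$, span $\F_2^r$ and are independent. For such a set, the intersection $U(J)$ of its span with $\F_2^D$ belongs to $\mathcal L$. No other set contributes to $T$. For $U\in\mathcal L$, let $\nu_U$ be the number of these sets with $U(J)=U$.

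Let $M$ be the matrix indexed by $\mathcal L$ with $M_{UU'}=1$ if $U\cap U'=0$, and $M_{UU'}=0$ otherwise. We regard $M$ as an integer matrix. Then $(M\nu)_U$ is the number of bases of $\F_2^r/U$ formed by columns of $C$. So $35$ instances of \textsc{Bases mod $16$} give $M\nu$ modulo $16$.

The complements of a fixed member of $\mathcal L$ are the graphs of the $16$ linear maps between two planes. Of these, $6$ are also complements of a given complement, and $8$ are also complements of a given subspace meeting the fixed one in dimension one. Writing $\mathbf 1$ for the all-ones vector, we therefore have
\[
M^2+2M=8I+8\,\mathbf 1\mathbf 1^t .
\]

Let $\chi$ be the indicator vector of those $U$ that are complements of all three coordinate subspaces $\F_2^{R_i}$. Then $T=\chi^t\nu$. A complement of $\F_2^{R_3}$ is the graph of a $2\times2$ matrix, and each of the other two conditions fixes one diagonal entry of that matrix. So $\chi^t\mathbf 1=4$. It follows that
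\[
8T\equiv\chi^t(M+2I)\,M\nu\pmod{16},
\]
which determines the parity of $T$.
\end{proof}

\begin{proposition}\label{prop:delta}
\textsc{Feasible sets mod $8$} is $\#_2$P-hard, even for alternating matrices.
\end{proposition}

\begin{proof}
We first note that, for an alternating matrix $A$, counting the feasible sets that contain a prescribed set $F$ reduces to the unrestricted problem. Take $f\in F$. If its row is zero, there are no such sets. Otherwise choose $e$ with $A_{ef}=1$. The principal pivot on $\{e,f\}$ is alternating, and its feasible sets are the sets $Y\bigtriangleup\{e,f\}$ with $Y$ feasible in $A$~\cite{Tucker}. So we may pivot and delete $f$, also deleting $e$ if $e\in F$. Repeating this removes $F$.

Let $N$ be an alternating matrix indexed by $D$, and let $I_D$ be the $r\times4$ matrix of unit vectors of the dangling rows. Consider
\[
A=\begin{pmatrix}0&C&I_D\\C^t&0&0\\I_D^t&0&N\end{pmatrix},
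\]
and let $F$ consist of the indices of the first and third blocks. For a set $J$ of columns of $C$, expanding the Pfaffian gives
\[
\Pf A[F\cup J]=\sum_{R\subseteq D,\ |R|=r-|J|}x_R(J)\,\Pf N[D-R].
\]
This vanishes unless $|J|$ is $r$, $r-2$ or $r-4$. The numbers of feasible sets $F\cup J$ with $|J|=r$ and with $|J|=r-4$ are each either zero or an instance of \textsc{Bases mod $8$}, which Proposition~\ref{prop:eight} solves. So we can find, modulo $8$, the number of sets $J$ of size $r-2$ with
\[
\sum_{|R|=2}x_R(J)\,\Pf N[D-R]=1 .
\]

The six Pfaffians here are the entries of $N$, which we may choose freely. In particular, the left-hand side can be made any sum of $x_{R_1}$, $x_{R_2}$ and $x_{R_3}$. For $x,y,z\in\{0,1\}$, with $\oplus$ denoting addition modulo $2$, we have the integer identity
\[
4xyz=x+y+z-(x\oplus y)-(x\oplus z)-(y\oplus z)+(x\oplus y\oplus z).
\]
Summing it over $J$ shows that seven choices of $N$ determine $4T$ modulo $8$.
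\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The algorithms are Propositions~\ref{prop:eight} and~\ref{prop:four}. If $k$ does not divide $8$, then it is divisible by an odd prime or by $16$, so Propositions~\ref{prop:odd} and~\ref{prop:sixteen} complete the first part.

If $k$ does not divide $4$, then it is divisible by an odd prime or by $8$. The second case is Proposition~\ref{prop:delta}. The first follows from Proposition~\ref{prop:odd}, because the bases of $(I\,|\,X)$ are in bijection with the feasible sets of the alternating matrix $\left(\begin{smallmatrix}0&X\\X^t&0\end{smallmatrix}\right)$.
\end{proof}

\section{Further examples}\label{sec:examples}

\begin{example}
The smallest failure of total unimodularity with entries in $\{0,\pm1\}$ is given by
\[
C=\begin{pmatrix}1&0&1&1\\0&1&1&-1\end{pmatrix}.
\]
There are five bases and one defective set. At $w=1$ we have $L=3I$, $Z=9$ and
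\[
K=\frac13\begin{pmatrix}1&0&1&1\\0&1&1&-1\\1&1&2&0\\1&-1&0&2\end{pmatrix}.
\]
Both $\sum K_{ef}^2K_{fe}$ and $\sum(1-K_{ee})K_{ef}K_{ff}$ equal $22/27$. So $\Phi=44/27\equiv0\pmod4$. This differs from $r=2$, which detects the minor $-2$. Theorem~\ref{thm:main} gives $9(1+4-2\Phi)\equiv5\pmod8$ for the number of bases.
\end{example}

\begin{example}
Let the columns of $C$ be the seven non-zero $0/1$ vectors of length three, so that $C$ represents the Fano matroid. The cokernel of $CC^t$ has order $32$, whereas there are $28$ bases. The difference comes from the unique defective set $\{110,101,011\}$. Here $Z$ is even at $w=1$, so the variable $t$ in Proposition~\ref{prop:eight} is needed.
\end{example}

Two questions remain. The first is whether the congruence in Theorem~\ref{thm:char} can be tested deterministically without appeal to Seymour's theorem, and in particular whether total unimodularity lies in NC.

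The second is whether principally unimodular skew-symmetric matrices, whose structure is studied in~\cite{BCG}, can be recognised in polynomial time. By~\eqref{eq:pf} and Proposition~\ref{prop:delta}, it is $\#_2$P-hard to find the parity of the number of principal Pfaffians congruent to $2$ modulo $4$. So Theorem~\ref{thm:main} has no efficiently computable analogue for all skew-symmetric matrices unless $\mathrm{NP}=\mathrm{RP}$. The matrices in our reduction are far from principally unimodular, however, and this leaves room for a test that only has to detect a first violation.

\end{document}
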